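\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[all]{xy}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\lra}{\longrightarrow}
\newcommand{\ox}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title{Skew constraints and bijective antipodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A bialgebra and its opposite each make vector spaces into a skew-closed category.
For a Hopf algebra, the first associativity constraint is invertible while the second need not be.
Using the two together, this paper proves Skryabin's conjecture that every noetherian Hopf algebra has a bijective antipode.
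The chain condition is needed on one side only, and the result extends to Hopf algebras over any commutative ring and to weak Hopf algebras over a field.
The antipode of a Hopf algebra over a field is also shown to be surjective when the Gelfand-Kirillov dimension is finite, and bijective when there is a polynomial identity.
\end{abstract}

\tableofcontents

\section{Introduction}\label{Intro}

\noindent That a finite-dimensional Hopf algebra has a bijective antipode goes back to Larson-Sweedler \cite{LarSw}; Pareigis \cite{Par} treated finitely generated projective Hopf algebras over a commutative ring.
In infinite dimensions the antipode can fail to be surjective (Takeuchi \cite{Tak}) and can fail to be injective (Schauenburg \cite{Sch}).

Serge Skryabin \cite{Skr2006} proved that the antipode is injective for every stably finite Hopf algebra, and bijective for a noetherian Hopf algebra which is semiprime, or is finitely generated and satisfies a polynomial identity.
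He conjectured that it is bijective for every noetherian Hopf algebra; also see the survey \cite{Good}.
The conjecture was confirmed in the Artin-Schelter Gorenstein case by L\"u-Oh-Wang-Yu \cite{LOWY} and in the residually finite-dimensional case by Skryabin \cite{Skr2021}.
Rogalski-Won-Zhang \cite{RWZ} obtained the Artin-Schelter Gorenstein case for weak Hopf algebras.
These are the strongest results known to us, and each assumes something beyond the chain condition.

The skew-monoidal categories of Szlach\'anyi \cite{Szl} and the skew-closed categories of Street \cite{SkCl} have constraints which satisfy coherence axioms but need not be invertible.
It is shown in \cite{SkCl} that the axioms and representability arguments remain effective without the inverses.
That setting is related to the present problem because bijectivity of the antipode is exactly invertibility of a certain skew associativity constraint.
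We study that constraint through the natural transformation it represents, and show that injectivity of one component can force injectivity of them all.

In this way we prove Skryabin's conjecture, assuming the chain condition on just one side (Theorem~\ref{Noeth}).
More generally, the antipode is surjective as soon as its image satisfies the strong rank condition (Theorem~\ref{Surj}).
This applies to all Hopf algebras of subexponential growth, and it leads to bijectivity for all Hopf algebras with a polynomial identity or of finite uniform dimension.
The last two sections extend the noetherian theorem to an arbitrary commutative base ring, with no flatness assumption (Theorem~\ref{Base}), and to weak Hopf algebras (Theorem~\ref{Weak}).

The material of Sections~\ref{Two} and~\ref{Rank} is known, and Proposition~\ref{Inj} is Skryabin's.
So is the strategy of approaching surjectivity through denominators: the criterion of \cite[Theorem A]{Skr2006} assumes a perfect overring which is an essential extension of the Hopf algebra.
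Here the denominator is found by counting equations and unknowns, and no overring is needed.

\section{Two skew-closed structures}\label{Two}

Except in Section~\ref{Ring}, we work over an arbitrary field $k$.
We write $[X,Y]$ for the space of linear functions from $X$ to $Y$.
Comultiplications are written $\Delta h = h_1\ox h_2$ and left coactions are written $x\mapsto x_{-1}\ox x_0$, with summation understood.
Counits are denoted by $\eps$ and antipodes by $S$.
Convolution is given by $(f\ast g)(c) = f(c_1)g(c_2)$.
Recall that an antipode reverses multiplication and comultiplication, and that a coalgebra is the union of its finite-dimensional subcoalgebras.

Let $B$ be a bialgebra. Then $B\ox -$ is a closed comonad on vector spaces.
By \cite[Sections 2 and 8]{SkCl}, it determines a left skew-closed structure with hom $[B\ox Y,Z]$, whose corresponding left skew-monoidal structure consists of the following data (also see \cite{SkMon} and \cite{Szl}):
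\begin{itemize}
\item[(i)] the tensor product $X\ox B\ox Y$ of $X$ and $Y$,
\item[(ii)] the unit object $k$,
\item[(iii)] left and right unit constraints induced by the counit and unit of $B$,
\item[(iv)] the associativity constraint
$$(x\ox g\ox y)\ox h\ox z \longmapsto x\ox gh_1\ox (y\ox h_2\ox z) \ .$$
\end{itemize}
The opposite bialgebra $B^{\op}$ gives a second such structure.
The two associativity constraints are thus determined by the fusion operators \cite{Fusion}
\begin{equation}\label{fusion}
u(g\ox h) = gh_1\ox h_2 \qquad \text{and} \qquad v(g\ox h) = h_1g\ox h_2 \ .
\end{equation}
It is well known that $u$ is invertible if and only if $B$ has an antipode, and that $v$ is then invertible if and only if the antipode is bijective.

We need one property of each constraint.
For right $B$-modules $W$ and $W'$, the space $W\ox W'$ is a right $B$-module by way of $\Delta$.

\begin{proposition}\label{Free}
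If $B$ is a Hopf algebra and $W$ is a right $B$-module then $W\ox B$ is a free right $B$-module.
\end{proposition}
\begin{proof}
The formula for $u$ defines a module morphism $w\ox h\mapsto wh_1\ox h_2$ from the free right module on the vector space $W$ to $W\ox B$.
Its inverse is $w\ox h\mapsto wS(h_1)\ox h_2$.
\end{proof}

Now fix a left $B$-comodule $V$. The formula for $v$ defines
$$v_V : B\ox V\lra B\ox V \ , \qquad g\ox x\longmapsto x_{-1}g\ox x_0 \ .$$
This is a morphism of right $B$-modules, where $B$ acts on the first factor only.
The module $B\ox V$ represents the functor $W\mapsto [V,W]$.
Under the Yoneda lemma, $v_V$ corresponds to the natural transformation with components
\begin{equation}\label{t}
t_W : [V,W]\lra [V,W] \ , \qquad (t_Wf)(x) = f(x_0)x_{-1} \ .
\end{equation}
On $[V,W\ox W']$ we can also apply the constraint to one factor at a time:
$$(t'f)(x) = f(x_0)(x_{-1}\ox 1) \ , \qquad (t''f)(x) = f(x_0)(1\ox x_{-1}) \ .$$
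The identity underlying the pentagon axiom for the second structure then takes the following form.

\begin{proposition}\label{Pent}
For any bialgebra $B$ and right $B$-modules $W$ and $W'$, the following triangle commutes.
\begin{equation}\label{triangle}
\begin{aligned}
\xymatrix{
[V,W\ox W'] \ar[rr]^-{t_{W\ox W'}} \ar[rd]_-{t''} && [V,W\ox W'] \\
& [V,W\ox W'] \ar[ru]_-{t'} & }
\end{aligned}
\end{equation}
\end{proposition}
\begin{proof}
By coassociativity of the coaction, both paths take $f$ to the function $x\mapsto f(x_0)(x_{-2}\ox x_{-1})$.
\end{proof}

\section{The strong rank condition}\label{Rank}

A nonzero ring $B$ satisfies the {\em left strong rank condition} when there is no injective morphism of left modules $B^{n+1}\lra B^n$ for any $n$ (see \cite[Section~1]{Lam}).
The {\em right} condition is defined using right modules.
A ring is {\em stably finite} when every square matrix over it with a one-sided inverse is invertible.
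Equivalently, every surjective endomorphism of a finitely generated free module is injective.

\begin{example}\label{Uniform}
Suppose $B$ has finite left uniform dimension $d>0$; every nonzero left noetherian ring has this property.
Then $B^n$ has uniform dimension $nd$.
So $B^{n+1}$ cannot embed in $B^n$, and $B^n\cong B^n\oplus M$ implies $M=0$.
Therefore $B$ satisfies the left strong rank condition and is stably finite.
\end{example}

\begin{example}\label{Growth}
Say that a nonzero algebra $B$ has {\em subexponential growth} when $(\dim U^m)^{1/m}$ tends to $1$ for each finite-dimensional subspace $U$ containing $1$.
This property passes to subalgebras, and it holds when $B$ has finite Gelfand-Kirillov dimension.
It implies both strong rank conditions.
For, suppose a matrix with entries in $U$ defines an injection $B^{n+1}\lra B^n$.
Restricting to vectors with entries in $U^m$, we obtain
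$$(n+1)\dim U^m \le n\dim U^{m+1} \ ,$$
so that $\dim U^m\ge (1+1/n)^m$ for all $m$.
\end{example}

\begin{example}\label{PI}
A nonzero algebra satisfying a polynomial identity has subexponential growth, since its finitely generated subalgebras have finite Gelfand-Kirillov dimension (Berele's theorem; see \cite[Chapter~10]{KL}).
It is also stably finite.
Indeed, each matrix algebra over it satisfies a multilinear identity \cite[Chapter~13]{MR}, whereas an algebra with elements $x$ and $y$ such that $xy=1\ne yx$ contains systems of matrix units of every size \cite{Jac}.
\end{example}

\section{One injective component suffices}\label{One}

\begin{theorem}\label{Key}
Suppose $B$ is a Hopf algebra satisfying the left strong rank condition and $V$ is a finite-dimensional left $B$-comodule.
If the component $t_B$ of \eqref{t} is injective then $t_W$ is injective for every right $B$-module $W$, and $v_V$ is surjective.
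\end{theorem}
\begin{proof}
Let $\xi_1,\dots ,\xi_n$ be a basis of $[V,k]$.
It is also a basis of $[V,B]$ as a left $B$-module, and $t_B$ is left $B$-linear.
Consider the morphism of left modules
$$[V,B]^n\oplus B\lra [V,B]^n \ , \qquad (z_1,\dots ,z_n,b)\longmapsto (t_Bz_i-b\xi_i)_{1\le i\le n} \ .$$
Its domain is free of rank $n^2+1$ and its codomain is free of rank $n^2$.
So there exist $z_1,\dots ,z_n$ and $b$, not all zero, such that
\begin{equation}\label{denominator}
t_Bz_i = b\xi_i \qquad \text{for all } i \ .
\end{equation}
Since $t_B$ is injective, we must have $b\ne 0$.

Take $f:V\lra W$ with $t_Wf=0$. Write $f(x)=\sum_i\xi_i(x)w_i$ with $w_i\in W$, and define
$$y:V\lra W\ox B \ , \qquad y(x)=\sum_i w_i\ox z_i(x) \ .$$
By \eqref{denominator}, we have
\begin{equation}\label{halfway}
(t''y)(x) = \sum_i w_i\ox \xi_i(x)b = f(x)\ox b \ .
\end{equation}
Commutativity of \eqref{triangle} now gives
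$$(t_{W\ox B}\,y)(x) = (t't''y)(x) = (t_Wf)(x)\ox b = 0 \ .$$

By Proposition~\ref{Free}, the module $W\ox B$ is a direct sum of copies of $B$.
Naturality of $t$ with respect to the projections shows that $t_{W\ox B}$ is injective.
Hence $y=0$.
Then \eqref{halfway} gives $f(x)\ox b=0$ for all $x$, so $f=0$.
This proves that $t_W$ is injective.

Finally, $t_W$ is precomposition with $v_V$ on module morphisms $B\ox V\lra W$.
Taking $W$ to be the cokernel of $v_V$, we see that this cokernel is zero.
\end{proof}

\section{Bijective antipodes}\label{Bij}

Let $H$ be a Hopf algebra. The image $S(H)$ of its antipode is a Hopf subalgebra.
Reversing both the multiplication and the comultiplication of $H$ gives a Hopf algebra $H^{\op ,\mathrm{cop}}$ with the same antipode; this allows us to interchange left and right in the hypotheses below.
For a subcoalgebra $C$ of $H$, we write $\iota : C\lra H$ for the inclusion and keep the name $S$ for the restriction of the antipode.
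These are mutually inverse in the convolution algebra $[C,H]$.

\begin{theorem}\label{Surj}
If $S(H)$ satisfies the left or the right strong rank condition then $S(H)=H$.
In particular, every Hopf algebra of subexponential growth, and so every Hopf algebra of finite Gelfand-Kirillov dimension, has a surjective antipode.
\end{theorem}
\begin{proof}
We may assume that $B=S(H)$ satisfies the left condition.
Let $C$ be a finite-dimensional subcoalgebra of $H$.
Since $S$ reverses comultiplication, the formula $c\mapsto S(c_2)\ox c_1$ makes $C$ a left $B$-comodule.
For this comodule, \eqref{t} becomes
$$(t_Wf)(c) = f(c_1)S(c_2) \ .$$
If $f:C\lra B$ satisfies $t_Bf=0$ then, calculating in $[C,H]$, we have $f=f\ast S\ast \iota =0$.
So $t_B$ is injective.
By Theorem~\ref{Key}, every $t_W$ is injective.

Take $W$ to be the right $B$-module $H/B$, and define $f:C\lra W$ by $f(c)=c+B$. Then
$$(t_Wf)(c) = c_1S(c_2)+B = \eps (c)1+B = 0 \ .$$
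Hence $f=0$, which means $C\subseteq B$.
As $C$ was arbitrary, $B=H$.
The last sentence of the theorem follows from Example~\ref{Growth}.
\end{proof}

We can now prove Skryabin's conjecture.

\begin{theorem}\label{Noeth}
Every left or right noetherian Hopf algebra has a bijective antipode.
Consequently a Hopf algebra is left noetherian if and only if it is right noetherian.
\end{theorem}
\begin{proof}
The algebra $S(H)$ is a quotient of $H^{\op}$ and so is noetherian on one side.
By Example~\ref{Uniform} and Theorem~\ref{Surj}, the antipode is surjective.

The kernels of the powers of $S$ form an ascending chain of two-sided ideals, so $\ker S^m=\ker S^{m+1}$ for some $m$.
If $S(h)=0$, write $h=S^m(g)$; then $g\in \ker S^{m+1}=\ker S^m$, so $h=0$.
Thus $S$ is an algebra isomorphism $H^{\op}\cong H$.
\end{proof}

Without a chain condition, injectivity is supplied by \cite[Theorem A]{Skr2006}.
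We include a proof for completeness.

\begin{proposition}[Skryabin]\label{Inj}
A stably finite Hopf algebra has an injective antipode.
\end{proposition}
\begin{proof}
Let $C$ be a finite-dimensional subcoalgebra of $H$ and put $K=C\cap \ker S$.
Since $K$ is a coideal, the functions vanishing on $K$ form a unital subalgebra $D$ of $[C,H]$, and $D$ contains $S$.
So $S\ast -$ induces an endomorphism of the finitely generated free right $H$-module $[C,H]/D\cong [K,H]$.
This endomorphism is surjective because $S$ is invertible in $[C,H]$.
By stable finiteness it is injective.
Since $S\ast \iota$ lies in $D$, so does $\iota$. Therefore $K=0$.
\end{proof}

\begin{theorem}\label{General}
A stably finite Hopf algebra satisfying the left or the right strong rank condition has a bijective antipode.
In particular, the antipode of $H$ is bijective in each of the following cases:
\begin{itemize}
\item[(i)] $H$ has finite uniform dimension on one side,
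\item[(ii)] $H$ satisfies a polynomial identity,
\item[(iii)] $H$ is stably finite and has subexponential growth.
\end{itemize}
\end{theorem}
\begin{proof}
By Proposition~\ref{Inj}, the antipode is injective and $S(H)\cong H^{\op}$ as algebras.
So Theorem~\ref{Surj} applies.
The three cases follow from Examples~\ref{Uniform}, \ref{PI} and~\ref{Growth} respectively.
\end{proof}

\begin{remark}
Takeuchi's example \cite{Tak} shows that the rank condition cannot be omitted from Theorem~\ref{Surj}.
We do not know whether stable finiteness can be omitted from case (iii) of Theorem~\ref{General}.
From a growth condition alone we have proved only surjectivity.
\end{remark}

\section{Hopf algebras over a commutative ring}\label{Ring}

Over a commutative ring, a coalgebra need not be exhausted by finite subcoalgebras.
However, the chain condition allows a reduction to the case of a field.

\begin{theorem}\label{Base}
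Suppose $H$ is a Hopf algebra over a commutative ring $R$.
If $H$ is left or right noetherian as a ring then its antipode is bijective.
\end{theorem}
\begin{proof}
The counit exhibits $R$ as a quotient of $H$, so $R$ is noetherian.
For each ideal $I$ of $R$, the quotient $H/IH$ is a Hopf algebra over $R/I$ and is noetherian on one side.
If its antipode is surjective then it is bijective, by the second paragraph of the proof of Theorem~\ref{Noeth}.

Suppose $S$ is not surjective.
Choose $I$ maximal among the ideals for which the antipode of $H/IH$ is not surjective, and replace $R$ and $H$ by $R/I$ and $H/IH$.
Now the $R$-module $M=H/S(H)$ is nonzero, while the antipode of $H/rH$ is bijective for each nonzero $r\in R$.
In particular,
\begin{equation}\label{divisible}
M=rM \qquad \text{for all nonzero } r\in R \ .
\end{equation}
For nonzero $r$ and $s$ this gives $rsM=M\ne 0$, so $R$ is an integral domain.

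Let $F$ be the field of fractions of $R$.
The Hopf algebra $F\ox_RH$ over $F$ is a central localization of $H$ and so is noetherian on one side.
By Theorem~\ref{Noeth}, we have $F\ox_RM=0$.
Thus, given $h\in H$, there are $g\in H$ and a nonzero $r\in R$ with $rh=S(g)$.
The antipode of $H/rH$ is injective, so $g=rg'$ for some $g'\in H$.
Then $r(h-S(g'))=0$.
This shows that $H=S(H)+T$, where $T$ is the ideal of $R$-torsion elements of $H$.

Since $T$ is finitely generated as a one-sided ideal, there is a nonzero $s\in R$ with $sT=0$.
Hence $sM=0$, contradicting \eqref{divisible}.
\end{proof}

\section{Weak Hopf algebras}\label{WeakSec}

The skew structures of \cite{Szl} arise from bialgebroids, and bialgebroids with a separable Frobenius base amount to weak bialgebras.
We return to a field $k$ and carry the noetherian theorem over to that setting.

A {\em weak bialgebra} \cite{BNS} is an algebra and coalgebra $H$ whose comultiplication is multiplicative and which satisfies
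$$1_1\ox 1_2\ox 1_3 = (\Delta 1\ox 1)(1\ox \Delta 1) = (1\ox \Delta 1)(\Delta 1\ox 1) \ ,$$
$$\eps (fgh) = \eps (fg_1)\eps (g_2h) = \eps (fg_2)\eps (g_1h) \ .$$
Put $\eps_t(h)=\eps (1_1h)1_2$ and $\eps_s(h)=1_1\eps (h1_2)$, and write $H_t$ and $H_s$ for the images of these functions.
Call $H$ a {\em weak Hopf algebra} when there is a linear function $S:H\lra H$ with
\begin{equation}\label{WH1}
\mathrm{id}\ast S=\eps_t \ , \qquad S\ast \mathrm{id}=\eps_s \ , \qquad S\ast \mathrm{id}\ast S=S \ .
\end{equation}

We use the following standard facts from \cite[Section~2]{BNS}; they do not require finite dimensionality (see \cite{BCJ}).
The antipode $S$ is an anti-morphism of algebras and of coalgebras, and is also an antipode for $H^{\op ,\mathrm{cop}}$.
The subspaces $H_t$ and $H_s$ are finite-dimensional semisimple subalgebras, each mapped bijectively onto the other by $S$, and $\Delta 1\in H_s\ox H_t$.
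Moreover,
\begin{align}
\eps_t\ast \mathrm{id} &= \mathrm{id} = \mathrm{id}\ast \eps_s \ , \label{WH2}\\
h_1S(h_2)\ox h_3 &= S(1_1)\ox 1_2h \ , \label{WH3}\\
S(h_1)h_2\ox h_3 &= 1_1\ox h1_2 \ , \label{WH4}\\
h_1\ox h_2S(h_3) &= 1_1h\ox 1_2 \ . \label{WH5}
\end{align}
By \eqref{WH1} and \eqref{WH2}, the functions $\eps_t$ and $\eps_s$ are convolution idempotents with $\eps_s\ast S=S=S\ast \eps_t$.

Fix a weak Hopf algebra $H$ and a finite-dimensional subcoalgebra $C$, with inclusion $\iota$.
Put $B=S(H)$. This is a subalgebra and a subcoalgebra containing $H_t$ and $H_s$.
Call $b\in B$ a {\em denominator} for $C$ when $bC\subseteq B$ and the function $z\mapsto bz$ is injective on $H_t$.

The next proof is the second half of the proof of Theorem~\ref{Key}, written out for the module $H/B$ so that the weak unit can be followed through it.
The role of $y$ is played by $c\mapsto c_1\ox bc_2$.

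\begin{proposition}\label{WeakDense}
If $C$ has a denominator then $C\subseteq B$.
\end{proposition}
\begin{proof}
Let $b$ be a denominator and take $c\in C$.
Since $bC\subseteq B$ and $B$ is a subcoalgebra, the element
$$X = c_1S\big((bc_2)_1\big)\ox (bc_2)_2$$
lies in $H\ox B$. Using \eqref{WH3}, we have
$$X = c_1S(c_2)S(b_1)\ox b_2c_3 = S(b_11_1)\ox b_21_2c = S(b_1)\ox b_2c \ ,$$
which lies in $B\ox H$. Therefore $X\in B\ox B$.

The operator $u$ of \eqref{fusion} maps $B\ox B$ into itself.
So, by \eqref{WH4},
$$u(X) = S(b_1)b_2c_1\ox b_3c_2 = 1_1c_1\ox b1_2c_2 = c_1\ox bc_2$$
lies in $B\ox B$.
This holds for all elements of $C$, so $c_1\ox bc_2\ox c_3$ lies in $B\ox B\ox C$.
By \eqref{WH5}, it follows that
$$1_1c\ox b1_2 = c_1\ox bc_2S(c_3) \in B\ox H \ .$$
Choose a linear function $\lambda :H\lra k$ with $\lambda (bz)=\eps (z)$ for all $z\in H_t$.
Applying $1\ox \lambda$, we find that $c=1_1c\,\eps (1_2)$ lies in $B$.
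\end{proof}

To find a denominator we must compare two projective modules which need not be free.
The count is made with Goldie's reduced rank, of which we need the following properties (see \cite[4.1.2]{MR}).
Let $B$ be a left noetherian ring and let $N$ be its largest nilpotent ideal.
Each finitely generated left $B$-module $M$ has a reduced rank $\rho (M)\in \mathbb{N}$, and $\rho$ is additive on short exact sequences.
If $\rho (M)=0$ then each element of $M$ is annihilated by some $b\in B$ whose image in $B/N$ is neither a left nor a right zero divisor.

\begin{proposition}\label{WeakDenom}
If $H$ is right noetherian then $C$ has a denominator.
\end{proposition}
\begin{proof}
The ring $B$ is left noetherian.
The convolution algebra $A=[C,B]$ contains the restrictions of $\eps_s$, of $\eps_t$, and of $S^j$ for $j\ge 1$.
It is a finitely generated free left $B$-module, and convolution on the right by any of its elements is $B$-linear.
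Put
$$P_s=A\ast \eps_s \qquad \text{and} \qquad P_t=A\ast \eps_t \ .$$

We first show that $P_s\cong P_t$ as left $B$-modules.
The algebra morphism $S^2$ restricts to automorphisms of $H_s$ and $H_t$.
Choose $m\ge 1$ such that $\sigma =S^{2m}$ fixes all the central idempotents of these two algebras.
Take a basis $c^1,\dots ,c^n$ of $C$ and write $\Delta c^j=\sum_ic^i\ox d^{ij}$.
Identify $f\in A$ with the row $(f(c^j))\in B^n$.
Then, for $e\in A$, the function $-\ast e$ is right multiplication by the matrix $(e(d^{ij}))$.
For $e=\eps_s$ this is an idempotent matrix $E$ over $H_s$, and for $e=\sigma \eps_s$ it is $\sigma (E)$.

Entrywise application of $\sigma$ is a $k$-linear bijection $H_s^nE\lra H_s^n\sigma (E)$ which commutes with the central idempotents of $H_s$.
So corresponding isotypic components of these semisimple modules have equal dimensions, and the modules are isomorphic.
Extending scalars to $B$, and arguing in the same way with $H_t$, we obtain
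$$P_s\cong A\ast \sigma \eps_s \qquad \text{and} \qquad P_t\cong A\ast \sigma \eps_t \ .$$
Composition with the algebra morphism $\sigma$ preserves convolution.
Applying it to \eqref{WH1} and \eqref{WH2}, we see that the elements $\sigma$ and $\sigma S$ of $A$ give mutually inverse morphisms
\begin{equation*}
\xymatrix@C=5pc{
A\ast \sigma \eps_s \ar@<.6ex>[r]^-{-\,\ast\, \sigma S} & A\ast \sigma \eps_t \ar@<.6ex>[l]^-{-\,\ast\, \sigma} \ .}
\end{equation*}
Therefore $P_s\cong P_t$.

Next, the $B$-linear function $-\ast S:P_s\lra P_t$ is injective, since in $[C,H]$ we have
$$f\ast S\ast \iota =f\ast \eps_s=f \qquad \text{for } f\in P_s \ .$$
Its cokernel therefore has reduced rank $\rho (P_t)-\rho (P_s)=0$.
Considering the class of $\eps_t$ in the cokernel, we obtain $f\in P_s$ and an element $b\in B$, not a zero divisor modulo $N$, with $b\eps_t=f\ast S$.
By \eqref{WH2},
$$b\iota =(b\eps_t)\ast \iota =f\ast S\ast \iota =f \ ,$$
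so $bC=f(C)\subseteq B$.

Finally, if $z\in H_t$ and $bz=0$ then $z\in N\cap H_t$.
This intersection is a nilpotent ideal of the semisimple algebra $H_t$, so $z=0$.
\end{proof}

\begin{theorem}\label{Weak}
Every left or right noetherian weak Hopf algebra over a field has a bijective antipode.
\end{theorem}
\begin{proof}
Passing to $H^{\op ,\mathrm{cop}}$ if necessary, we may assume that $H$ is right noetherian.
By Propositions~\ref{WeakDense} and~\ref{WeakDenom}, every finite-dimensional subcoalgebra lies in $S(H)$.
So $S$ is surjective.
The kernels of the powers of $S$ are two-sided ideals, and injectivity follows exactly as in the proof of Theorem~\ref{Noeth}.
\end{proof}

\end{document}
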